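\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\begin{document}
\title[Generic blow-up for the 2D Boussinesq equations]
{Generic finite time blow-up for the two-dimensional Boussinesq equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-dimensional (2D) inviscid Boussinesq equations are now known to develop singularities in finite
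time. The known examples rely on a boundary, a symmetry or a fine tuning of the data. We show that none
of these is needed in the classical H\"older setting. For every small $\al>0$, an open and dense set of
decaying finite energy data in $C^{1,\al}(\R^2)$ leads to blow-up in finite time. With linear damping of
any strength, the blow-up data still contain an open set. The singularity is produced by a cascade of
plane waves that corrects its own errors in shape, amplitude and inclination.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether finite time singularities are exceptional or typical for the incompressible 2D
Boussinesq equations
\begin{equation}\label{dbouss}
\begin{cases}
\p_t u+(u\cdot\na)u+\nu u=-\na p+\theta\mathbf{e}_2,\quad x\in\R^2,\ t>0,\\
\p_t\theta+(u\cdot\na)\theta+\lambda\theta=0,\qquad \na\cdot u=0,\\
u(x,0)=u_0(x),\quad\theta(x,0)=\theta_0(x).
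\end{cases}
\end{equation}
Here $u$, $p$ and $\theta$ are the velocity, the pressure and the temperature, $\mathbf{e}_2=(0,1)$, and
$\nu,\lambda\ge0$ are damping coefficients. The inviscid system, $\nu=\lambda=0$, is a basic model of
buoyancy driven flows. It also describes the 3D axisymmetric Euler equations away from the axis
(see, e.g., \cite{MB}).

\vskip .1in
Adhikari, Cao, Wu and Xu \cite{ACWX} used damping to approach the global regularity problem for the
inviscid system. They proved that suitably small data in $\mathring B^1_{\infty,1}$ give global solutions
when $\nu,\lambda>0$. Singularities of the inviscid system have since been found in several settings.
Elgindi and Jeong \cite{EJ} treated domains with a corner. Chen and Hou treated the half plane, first with
$C^{1,\al}$ data \cite{CH1}, following Elgindi's work on the Euler equations \cite{E}, and then with smooth
data \cite{CH2}. Elgindi and Pasqualotto \cite{EP} obtained $C^{1,\al}$ singularities in the whole plane.
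The layer cascades of C\'ordoba, Mart\'{\i}nez-Zoroa and Zheng \cite{CMZ} led to singularities with a force
\cite{CLM,AB}. After the construction \cite{OAI} for the 3D Euler equations, Chen, Hou and Xiang \cite{CHX}
obtained blow-up from smooth data on the torus without a force, and Shao, Wei and Zhang extended this to
the plane (see \cite[Theorem 1.4]{SWZ}).

\vskip .1in
These results leave open whether blow-up survives an arbitrary small error in the data. The stability
theorems of \cite{CH1,CH2} need a boundary and symmetric perturbations. The solution of \cite{EP} is shown
there to be stable up to finite codimension in a symmetry class. The smooth cascades adjust each layer to
the preceding ones. For the Euler equations, Elgindi, Ghoul and Masmoudi \cite[Question 1.5]{EGM} asked
whether a whole neighborhood of a blow-up datum blows up, and the answers in \cite{EGM,Sh} concern
axisymmetric perturbations in weighted spaces. To our knowledge, no open set of blow-up data for
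(\ref{dbouss}) in the plane has appeared in the literature.

\vskip .1in
Our goal is to construct such a set, and to show that without damping it is global existence that is
exceptional. Let $\cX^\al$ be the Banach space of pairs $(u,\theta)\in C^{1,\al}(\R^2)\cap L^2(\R^2)$ with
$\na\cdot u=0$. Let $\cX_0^\al$ be the closed subspace of pairs whose $C^{1,\al}$ norm on $\{|x|>R\}$ tends
to zero as $R\to\infty$. Every datum in $\cX^\al$ has a unique maximal classical solution.

\begin{thm}\label{main}
There is $\al_0>0$ such that the following holds for every $\al\in(0,\al_0)$.
\begin{enumerate}
\item Let $\nu,\lambda\ge0$. There is an open subset of $\cX^\al$, containing a compactly supported datum
that is smooth away from one point, on which every solution of (\ref{dbouss}) has a finite lifespan $T$ and
satisfies
\begin{equation}\label{rate}
\frac{C^{-1}}{(T-t)^2}\le\|\na\theta(t)\|_{L^\infty}\le\frac{C}{(T-t)^2},\qquad
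\|\na u(t)\|_{L^\infty}\le\frac{C}{T-t}.
\end{equation}
\item Let $\nu=\lambda=0$. The data with a global solution are nowhere dense in $\cX_0^\al$. That is, an open
and dense subset of $\cX_0^\al$ consists of data that blow up in finite time.
\end{enumerate}
\end{thm}

The perturbations allowed in Theorem \ref{main} obey no symmetry, sign or vanishing condition. Part (2) is
false when $\nu,\lambda>0$, since \cite{ACWX} then provides an open set of global solutions. In that case both
behaviors occur on open sets. The theorem has two limitations. The exponent $\al_0$ is very small, and
nothing is asserted about smooth data, which are not dense in $\cX_0^\al$. Moreover, we do not decide whether
(2) holds when exactly one of $\nu,\lambda$ vanishes.

\vskip .1in
The proof uses several known ideas. Weak disturbances at very many scales act on smaller scales through a
linear flow, which is the principle behind Elgindi's small $\al$ expansion \cite{E}. We arrange the
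disturbances in layers, as in \cite{CMZ,CLM}. Each layer acts as a plane wave on a linear flow. The amplitude
equation of such a wave is of a classical type \cite{CC}, and it appears in essentially the form used here in
\cite[(2.13)]{SWZ}. The waves are amplified by the Orr mechanism \cite{Orr} combined with buoyancy (compare
\cite{BBCD}).

\vskip .1in
The new point is that one fixed list of layers works for all nearby data. The linear flow is a strong,
nearly horizontal shear. A wave gives it a short kick when the shear turns the crests of the wave
perpendicular to the flow. Kicks of alternating sign attract the shape of the flow to a fixed one, much as
alternating gradients focus a particle beam \cite{CLS}. One further kick makes all later waves turn over twice,
and this amplifies them. The amplitude of the waves and the inclination of the shear are neutral at leading
order. They are stabilized by the component of gravity normal to the shear.

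\vskip .1in
Section 2 constructs the cascade at the level of ordinary differential equations. Section 3 proves
Theorem \ref{main}. An appendix records the local theory and an estimate for singular integrals.

\vskip .3in
\section{A stable cascade of plane waves}

This section proves Proposition \ref{cascade}, which says that a certain infinite sequence of plane waves
produces a singularity even when an error is made at every stage. We first fix the notation and list the
waves. The proof then rests on two lemmas and consists of four steps.

\vskip .1in
We use a small $\kappa>0$, a large integer $J$ and a large $M$, chosen in this order. We set
$$
\rho=4^{-J}J^{1/4},\qquad \ep=\frac{\kappa}{2\log M},\qquad \delta=M^{-10}.
$$
At the end of Section 3, (\ref{dbouss}) is reduced to
\begin{equation}\label{gb}
\p_tu+u\cdot\na u+\na p=\theta\bg,\qquad \p_t\theta+u\cdot\na\theta=0,\qquad\na\cdot u=0,
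\end{equation}
where $\bg=\ep M\,\Gamma(t)\mathbf{e}_2$ and $\|\Gamma-1\|_{C^1[0,2]}\le\delta$. All constants are uniform in
$\Gamma$.

\vskip .1in
Let $X(t,a)$ be the particle map with $X(0,a)=La$, where $L$ is a matrix with $\det L=1/M$. Put $D=\na_aX$ and
$\Theta(a)=\theta_0(La)$. Since $D^T(X_{tt}-\Theta\bg)$ is a gradient, the pair $(F,b)=(D(\cdot,a),\na\Theta(a))$
satisfies, for each $a$,
\begin{equation}\label{path}
\det F=1/M,\qquad F^T(F''-\bg\otimes b)\ \mbox{is symmetric}.
\end{equation}
A \emph{path} is a $C^2$ matrix $F(t)$ and a constant vector $b$ satisfying (\ref{path}). Given a path, vectors
$m\perp l$ and a number $\vartheta$, put $z=Fm$ and $\beta=b\cdot m$. A direct computation shows that
$(F+\eta\,z\otimes l,\ b+\vartheta l)$ is again a path if
\begin{equation}\label{amp}
\eta'=\Om/|z|^2,\qquad \Om'=(\vartheta-\beta\eta)\,\bg\cdot z .
\end{equation}
This is the effect of adding a plane wave. We mostly take $m=m_\si=(\si,1)$ and $l=l_\si=(1,-\si)$.

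\vskip .1in
Let $S_n={\rm diag}(\rho^{2n},\rho^{-2n})$. Passing to \emph{units $n$} means replacing
$(t,F,b,\si,z,\eta,\Om,\vartheta)$ by
$$
(\rho^{-n}t,\ FS_n,\ \rho^{2n}S_nb,\ \rho^{-4n}\si,\ \rho^{-2n}z,\ \rho^{4n}\eta,\ \rho^n\Om,\ \rho^{4n}\vartheta).
$$
This preserves (\ref{path}) and (\ref{amp}). The \emph{slope} of a vector with small polar angle $\varphi$ is
$\ep M\sin\varphi$. In the \emph{frame of slope $s$} we write $z=x\bt+M^{-1}y\bt^\perp$, where
$\bt=(\cos\varphi,\sin\varphi)$ has slope $s$. Then
\begin{equation}\label{frame}
|z|^2=x^2+y^2/M^2,\qquad \bg\cdot z=\Gamma\,(sx+\ep y\cos\varphi).
\end{equation}

\vskip .1in
We now list the waves, which we call layers. Let $\bt_0$ be the unit vector of slope $1$, and let $L$ have the
columns $4\bt_0$ and $-\frac38\bt_0+\frac1{4M}\bt_0^\perp$. Layer $0$ has $m_0=(1,0)$, $l_0=(0,1)$, $\vartheta_0=1$
and $c_0=\frac18$. Layer $k\ge1$ has $m_k=m_{\si_k}$, $l_k=l_{\si_k}$, $\vartheta_k=0$ and a coefficient $\gamma_k$.
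The layers $k\ge1$ are grouped into consecutive blocks $n=0,1,\dots$. We write $n_k$ for the block of layer $k$,
and $n_0=0$.

Put $E_n=4$ for even $n$ and $E_n=5$ for odd $n$, and let $\varsigma_n=(-1)^n$. Let $\bar y$ be the piecewise
linear function with the values $1,\frac16,\frac14$ at $1,\frac18,\frac1{64}$. Define $Y_n,\Sigma_n,h_n$ by
$$
Y_n=\frac{21}{22E_n},\qquad \frac{2J\Sigma_n}{Y_n^3}\int_{1/64}^1\frac{d\xi}{\bar y^3}=E_n^2,\qquad
h_n=2\Big(1+\frac1{E_n}\Big)Y_{n+1}4^J\rho^2 .
$$
Thus $\Sigma_n\asymp1/J$ and $h_n\asymp4^{-J}J^{1/2}$. We often drop the index $n$. In units $n$, block $n\ge1$ begins with
the $2J$ layers
$$
(\si,\gamma)=\Big(\varsigma\Sigma\,64^{J-i},\ \frac{Y^2}{\Sigma}4^{i-J}\Big),\quad
\Big(\frac{\varsigma\Sigma}8\,64^{J-i},\ -\frac27\,\frac{Y^2}{\Sigma}4^{i-J}\Big),\qquad i=0,\dots,J-1,
$$
except that the very first $\gamma$ is multiplied by $\frac{20}{21}$. It ends with the layer
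$$
(\si,\gamma)=\Big(-\frac{\varsigma h}{E},\ -\frac{1+1/E}{hE}\Big).
$$
Block $0$ consists of this last layer alone. Finally, let
$$
G_n=\tfrac12(\pi M)^2E_n^4h_n^3\,e^{(E_n-4)\kappa/E_n},\quad q=(G_0G_1)^{-1/2},\quad
c_k=\frac{64\gamma_k}{3\pi M\,G_0\cdots G_{n_k-1}}\quad(k\ge1).
$$
For fixed $J$ we have $q\asymp M^{-2}$ and $|c_k|\asymp M^{-1}q^{n_k}$.

\vskip .1in
Suppose that $(F_k,b_k)$, $k\ge0$, are paths on an interval $[0,t_*]$ with $F_k(0)=L$. Put $(F_{-1},b_{-1})=(L,0)$ and
$z_k=F_{k-1}m_k$. Let $(\eta_k,\Om_k)$ solve (\ref{amp}) for layer $k$ along $(F_{k-1},b_{k-1})$, with $\eta_k(0)=0$ and
$\eta_k'(0)=c_k$. Set $P_k=\eta_kz_k\otimes l_k$.

The proof below defines times $0=t_{-1}<t_0<t_1<\cdots$, where $t_n$ depends only on the paths on $[0,t_{n-1}]$.
We call $[t_{n-1},t_n)$ \emph{window $n$}, write $n_t$ for the window containing $t$, and consider only times that
lie in a window. We use the norms
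$$
|F|_j=\sum_{i=0}^2\rho^{ij}\,|\p_t^iF\,S_j|,\qquad
\|F\|_n=\sup_t\ q^{\,j-n}|F|_j(t)\quad\mbox{with }j=\min\{n,n_t\}.
$$

\begin{prop}\label{cascade}
There are $\kappa$ and $J$ such that the following holds for all large $M$. Assume that, on $[0,t_*]$ and for
all $k\ge0$,
\begin{equation}\label{err}
\|F_k-F_{k-1}-P_k\|_{n_k}\le\delta,\qquad |b_k-b_{k-1}-\vartheta_kl_k|\le\delta q^{n_k}.
\end{equation}
Then $t_n$ is defined whenever $t_{n-1}\le t_*$. We have $t_0\le\frac34$ and
$\frac1{10}\rho^{n-1}\le t_n-t_{n-1}\le\frac12\rho^{n-1}$ for $n\ge1$. Moreover, there is $C=C(J,M)$ such that, with
$j=\min\{n_k,n_t\}$,
\begin{equation}\label{cb}
|F_k|_j(t)\le C,\qquad \|P_k\|_{n_k}\le C .
\end{equation}
If $t'\le t$ and $j'=\min\{n_k,n_{t'}\}$, the transfer matrix of (\ref{amp}) for layer $k\ge1$, from time $t'$ in
units $j'$ to time $t$ in units $j$, has norm at most $Cq^{\,j'-j}$.
\end{prop}

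The first lemma describes a \emph{pass}, by which we mean a simple zero of the component $x$ of $z$.

\begin{lemma}\label{pass}
Consider (\ref{amp}), (\ref{frame}) with $\vartheta=0$ on a fixed compact interval, as $M\to\infty$. Assume that
$\beta\to1$, that $s$ converges, and that $x\to x_*$ in $C^2$, where $x_*$ has exactly one zero $\tau$, which is
interior and has $v=x_*'(\tau)\ne0$. Assume that $y$ is bounded in $C^1$ and $y(\tau)\to y_*\ne0$.
\begin{enumerate}
\item If $(\eta,\Om)$ converges at the left endpoint, then $|\eta|+|\Om|\le CM$. Before $\tau$ it converges to a
solution of
\begin{equation}\label{lim}
\eta'=\Om/x_*^2,\qquad \Om'=-sx_*\eta,
\end{equation}
which has a limit $\Om_-=\Om(\tau-)$. After $\tau$, $M^{-1}(\eta,\Om)$ converges to the bounded solution of
(\ref{lim}) with $\eta(\tau+)=\pi|vy_*|^{-1}e^{-\kappa y_*/v^2}\,\Om_-$.
\item If $(x,y,\beta)$ for two such systems differ by at most $d$ in $C^1\times C^0\times\R$, their transfer
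matrices across the interval differ by at most $CdM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translate time so that $x(0)=0$. Put $P=|z|^{-2}$, $Q=\beta\bg\cdot z$ and $\langle t\rangle=|t|+1/M$. Then
\begin{equation}\label{PQ}
P\le C\langle t\rangle^{-2},\qquad |Q|\le C(|t|+\ep),
\end{equation}
and $Q=\ep(y_*+o(1))+O(|t|)$. Let $\Phi$ be $1$ plus the integral of $P$ from the left endpoint. For $t\le0$ we
have $\Phi\le C/\langle t\rangle$, so $\int_{t\le0}|Q|\Phi\le C(1+\ep\log M)\le C$. Gronwall's inequality gives
$|\Om|\le C$ and $|\eta|\le C\Phi$ there. For $t\ge0$,
$$
\eta'=P\,\Om(0)-P\int_0^tQ\eta,\qquad \int_{t\ge0}P(t)\int_0^t|Q|\le C,
$$
and hence $|\eta|+|\Om|\le CM$. So far only (\ref{PQ}) has been used.

For $t\le0$, the identity $(\eta-\Phi\Om)'=-\Phi\Om'$ gives $\eta=\Phi\Om+O(1+|\log\langle t\rangle|+\ep\Phi)$. Therefore
$\Om'=-\ep y_*\Phi\Om+O(1)+o(\ep\Phi)$. For each $d>0$ we have $\ep\int_{-d}^0\Phi\to\kappa/(2v^2)$. Letting
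$M\to\infty$ and then $d\to0$, we find $\Om(0)\to e^{-\kappa y_*/(2v^2)}\Om_-$.

For $t\ge0$ let $\tilde\eta=\eta+\Om(0)\int_tP$, the integral extending to the right endpoint. Then
$$
\tilde\eta(0)=\Om(0)\int P+o(M)=\pi M|vy_*|^{-1}\Om(0)+o(M),
$$
and $\tilde\eta'=-P\int_0^tQ\eta=O(M+\ep M/\langle t\rangle)$. We use this bound and $|\eta-\tilde\eta|\le C/\langle t\rangle$
to replace $\eta$ by $\tilde\eta(t)$ in the last integral. This gives $\tilde\eta'=-\ep y_*tP\tilde\eta+O(M)$, up to a term
whose integral is $o(M)$. Since $\ep\int_0^dtP\to\kappa/(2v^2)$, a second factor $e^{-\kappa y_*/(2v^2)}$ appears. This
proves (1).

For (2) we may assume that $d$ is small. Reparametrize the second system by a diffeomorphism of the interval that is
$O(d)$-close to the identity in $C^1$ and makes the two zeros coincide. The two functions $x$ then have ratio $1+O(d)$.
Hence the coefficients $P,Q$ differ by at most $Cd$ times the bounds in (\ref{PQ}). Expand both transfer matrices in
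iterated integrals. The terms of order $i$ differ by at most $Cid\le C2^id$ times their majorant. The difference
is thus at most $Cd$ times the transfer matrix of the system whose coefficients are twice the bounds in (\ref{PQ}).
That matrix is $O(M)$ by the first paragraph.
\end{proof}

\vskip .1in
Lemma \ref{pass} leads to the following \emph{model} for the $x$-components $f,r$ of the two columns of $F$.
Between kicks, $f''=0$ and $r''=s$. Put
$$
W=fr'-f'r,\qquad r_\si=r+\si f .
$$
A wave with direction $\si$ obeys (\ref{lim}) with $x_*=r_\si$. At a zero of $r_\si$ we have $v=W/f$, and $y_*=1/f$
because $\det F=1/M$. With $\zeta=r_\si\eta$, define the \emph{strength} of the wave at this pass by
$$
\mathfrak a=\pi M\,\Om_-/W=-\pi M\,\zeta(\tau-)/f .
$$
After the pass the wave restarts with
\begin{equation}\label{restart}
\zeta=0,\qquad \zeta'=\mathfrak a\,|W|\,e^{-\kappa f/W^2}f .
\end{equation}
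The layers of the current block \emph{fire} in turn. Layer $k$ fires at the next zero $\tau_k$ of $r_{\si_k}$, and then
\begin{equation}\label{kick}
(f',r')\ \mbox{ jumps by }\ \mathfrak a_k\,|W|\,e^{-\kappa f/W^2}\,(f,r).
\end{equation}
The waves of later blocks do not act on $(f,r)$. Note that $W$ is continuous and $W'=sf$. Away from its own passes,
$\zeta$ solves the same linear equation as $f$, kicks included, and $\Om'=-s\zeta$. We denote by
$$
x_k(t)=v_k(t-\tau_k)+\tfrac s2(t-\tau_k)^2,\qquad v_k=(W/f)(\tau_k),
$$
the continuation of $r_{\si_k}$ when all later kicks are omitted.

In the next lemma we use units $n$. The constants are absolute, and $o(1)$ refers to $J\to\infty$. We say that block $n$
\emph{ends regularly with amplitude $A$} if its last layer has strength $\gamma A(1+o(1))$ and, just before it fires,
\begin{equation}\label{reg}
\varsigma f=EA^{-1/2}(1+O(\kappa)+o(1)),\quad \varsigma W=s^{1/2}EA^{-3/4}(1+o(1)),\quad f'=O(J).
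\end{equation}

\begin{lemma}\label{model}
There is $d_0>0$ with the following property. Let $|\log s|$, $|\log A|$, $|\log A'|\le2d_0$. Assume that block $n-1$
ends regularly with amplitude $A'$, and that the layers of block $n$ have strengths $\gamma_kA(1+O(J^{-1/2}))$.
Then they all fire, with $v_k>0$, and block $n$ ends regularly with amplitude $A$, at a time $\tau$. Afterwards $r$ becomes
negative, and without further kicks it returns to zero at the time $\tau+\Delta$, where $\Delta=2/E+O(d_0)$. In addition:
\begin{enumerate}
\item A wave $\si$ of a later block makes two passes, both within $O(h)$ of $\tau$. Its strength at the following
pass is $\mathcal G(\si)$ times its strength at the first of these two. With $\varkappa=-\varsigma\kappa A/(sE)$,
\begin{gather*}
\mathcal G(\si)=\tfrac12(\pi M)^2E^4h^3A^{-2}\exp\big((E-4)\varkappa+O(\kappa^2)+o(1)\big),\\
|\log\mathcal G(\si)-\log\mathcal G(\si')|\le C|\si-\si'|/h .
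\end{gather*}
\item If $t=\tau+\Delta+o(1)$, then, summing over the layers of block $n$,
$$
\sum_k\frac{\si_{k-1}-\si_k}{x_{k-1}(t)\,x_k(t)}=\frac{\varsigma A}2+O(\kappa)+o(1).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Changing the signs of $f,W,\si$ and $\kappa$ preserves the model. We may therefore take $\varsigma=1$ and let $\kappa$ have
either sign.

We first describe what follows a regular ending. Let $f$, $v=W/f$ and $H=r=hf/E$ be the values just before $\tau$, and put
\begin{equation}\label{Lam}
\Lambda=(1+1/E)\,Af^2E^{-2}e^{-\kappa f/W^2}=1+1/E+O(\kappa)+o(1).
\end{equation}
By (\ref{kick}), and up to factors $1+o(1)$, we have $r'=-(\Lambda-1)v$ and $f'=-\Lambda vf/H$ just after $\tau$. Thus $f$ and
$r$ change sign within a time $O(h)$, and $W$ changes sign within a time $O(h^{1/2})$. Up to factors $1+O(\kappa)+o(1)$,
\begin{equation}\label{arc}
\Delta=\frac{2v}{Es},\qquad W(\tau)\Delta=\frac2A,\qquad |f(\tau+\Delta)|=\frac{2(1+1/E)}{h\sqrt A}.
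\end{equation}
All later layers have $|\si|\le CJ^{-1/2}h$, so the next one fires at $\tau+\Delta+o(1)$.

We apply this to block $n-1$ and convert to units $n$. Put $\xi=-r/f$ and $y=1/f$. As long as $f,W>0$, we have
$$
\xi'=-W/f^2,\qquad y_\xi=f'/W,\qquad (W^2)_\xi=-2sy^{-3}.
$$
At $\xi=\si_k$ the slope $y_\xi$ increases by $\mathfrak a_ky^{-1}e^{-\kappa/(yW^2)}$. Between kicks $Wy_\xi$ is constant. During the
$i$-th pair of layers, measure $\xi$ in the unit $\Sigma\,64^{J-i}$ and $y$ in the unit $\sqrt A\,Y4^{J-i}$. By (\ref{arc}) and the choice
of $h_{n-1}$, the block is entered with
$$
y=\sqrt{A'/A}+O(\kappa)+o(1),\qquad y_\xi=O(J^{-1/2}),\qquad W\asymp J^{-1/4}.
$$
If $W$ were constant, $\kappa$ were zero and the strengths were exact, one pair would act on $(y,y_\xi)$ by the five operations
$$
y_\xi\mapsto y_\xi+\frac1y,\quad y\mapsto y-\frac78y_\xi,\quad y_\xi\mapsto y_\xi-\frac2{7y},\quad
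y\mapsto y-\frac7{64}y_\xi,\quad (y,y_\xi)\mapsto\Big(4y,\frac{y_\xi}{16}\Big).
$$
This map fixes $(1,-\frac1{21})$, which corresponds to $\bar y$. Its derivative there is
$$
\begin{pmatrix}-1/2&0\\ 8/7&-1/2\end{pmatrix},
$$
so the fixed point attracts. The factor $\frac{20}{21}$ in the first layer places our state in its basin when $d_0$ is small.

Near the fixed point, each pair increases $W^2$ by an amount comparable to $1/J$. Hence $W^2\asymp J^{-1/2}+i/J$, and $W$ changes by a
factor $1+O(J^{-1/2})$ during a pair. The exponent $\kappa/(yW^2)$ is $O(\kappa2^{i-J})$. The true map therefore differs from the
one above by $O(J^{-1/2}+\kappa2^{i-J})$. It follows that the distance to the fixed point after $i$ pairs is
$O((2/3)^i+J^{-1/2}+\kappa2^{i-J})$. Summing the increments of $W^2$ and using the definition of $\Sigma$, we get
$W^2=sE^2A^{-3/2}(1+o(1))$ at the end of the block.

During the last pairs $W$ is constant up to $o(1)$, and
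$$
y^{-1}e^{-\kappa/(yW^2)}=(y+\kappa/W^2)^{-1}\big(1+O(\kappa^2/y^2)\big).
$$
Thus $y+\kappa/W^2$ follows the unperturbed recursion up to $O(\kappa^2)+o(1)$. The line through $(1,1)$ with slope $-\frac1{21}$
takes the value $\frac{22}{21}$ at $\xi=0$. Hence $y+\kappa/W^2=\sqrt A/E+O(\kappa^2)+o(1)$ at $\xi=0$, and also at $\xi=-h/E$.
This proves (\ref{reg}) in the sharper form
\begin{equation}\label{sharp}
f=EA^{-1/2}\big(1-\varkappa+O(\kappa^2)+o(1)\big).
\end{equation}

We turn to (1). Since $\si=o(h)$, the function $r_\si$ vanishes at a time $\tau^+<\tau$ and at a time $\tau^->\tau$. Let $\mathfrak a$ be the
strength at $\tau^+$, and let $\varkappa'=-\kappa f/W^2=\varkappa+O(\kappa^2)+o(1)$. The following identities hold up to factors $1+o(1)$.
By (\ref{restart}), $\zeta'(\tau^+)=\mathfrak af^2e^{\varkappa'}v$. The graph of $\zeta$ on $[\tau^+,\tau^-]$ is asymptotically a triangle, so
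$$
\Om(\tau^-)=-s\int_{\tau^+}^{\tau^-}\zeta\,dt=-s\,\mathfrak af^2e^{\varkappa'}\frac{\Lambda H^2}{2v(\Lambda-1)},\qquad
f(\tau^-)=-\frac f{\Lambda-1}.
$$
After $\tau^-$ the Wronskian of $\zeta$ and $f$ is constant. Hence, exactly,
\begin{equation}\label{wr}
(\zeta/f)(t)=\zeta'(\tau^-)f(\tau^-)\int_{\tau^-}^tf^{-2}\,dt .
\end{equation}
The integral up to $\tau+\frac15$ equals $(1+o(1))/(ff')(\tau^-)\asymp h$. From then until the following pass, $f^{-2}dt=|d\xi|/|W|$ with
$|\xi|\le Ch$ and $|W|\ge c/h$, so the remaining part is $O(h^2)$. Using (\ref{restart}) once more, we obtain
$$
\mathcal G(\si)=(1+o(1))\,\frac{(\pi M)^2\,s\,h^3f^7}{2E^3W^2(\Lambda-1)^2}\,\exp\Big(\varkappa'-\frac{\varkappa'}{\Lambda-1}\Big).
$$
By (\ref{Lam}) and (\ref{sharp}), $\Lambda-1=E^{-1}(1-(E+1)\varkappa)+O(\kappa^2)+o(1)$. The coefficient of $\varkappa$ in $\log\mathcal G$ is therefore
$-7+2(E+1)+1-E=E-4$, as claimed. In the variables $(t-\tau)/h$ and $\si/h$, the times $\tau^\pm$ are simple roots of polynomials with
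bounded coefficients. So the factors evaluated at or between $\tau^\pm$ have logarithmic derivative $O(1/h)$ in $\si$. The same is true
of the integral in (\ref{wr}), because each endpoint contributes $1/|W|\le C$ to its derivative. This proves (1).

For (2), the first term is $O(hJ^{1/2})=o(1)$, since there $|\si_{k-1}|\asymp h\rho^{-4}$, $x_{k-1}\asymp\rho^{-2}$ and
$x_k\ge c\rho^{-2}J^{-1/2}$. In the other terms $f$ is linear on $[\tau_{k-1},\tau_k]$, so
$$
\si_{k-1}-\si_k=\frac{\widetilde W\,(\tau_k-\tau_{k-1})}{f(\tau_{k-1})f(\tau_k)}
$$
with an intermediate value $\widetilde W$ of $W$. In the $i$-th pair, $v_k\asymp W4^{J-i}$ and $\tau-\tau_k\asymp4^{J-i}/(JW)$. Since
$x_k\ge v_k(t-\tau_k)$, the terms with $4^{J-i}\le J^{1/2}$ or $4^{J-i}\ge J^2$ add up to $o(1)$. In the remaining terms,
$x_k=v_k(t-\tau_k)$ and $W=W(\tau)$ up to factors $1+o(1)$. They telescope to $(W(\tau)\Delta)^{-1}+o(1)$, and (\ref{arc}) gives (2).
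\end{proof}

\vskip .1in
\begin{proof}[Proof of Proposition \ref{cascade}]
Until the last paragraph, constants may depend on $J$ but not on $M$ or $n$, while those in $O(J^{-1/2})$, $O(\kappa)$ and
$O(\kappa^2)$ are absolute. We write $o_M(1)$ for a quantity that tends to zero as $M\to\infty$, uniformly in $n$. Every statement
about a time $t$ uses only earlier times, so we do not indicate the truncation at $t_*$.

Suppose that $t_{n-1}$ is known. Let $k_*$ be the layer preceding block $n$, and let $s_n$ be the slope of $z_{k_*}(t_{n-1})$. We work in
units $n$ and in the frame of slope $s_n$. Start the model at $t_{n-1}$, with $s=s_n$, from the $x$-components of $F_{k_*}$ and
$F_{k_*}'$ and from the actual amplitudes $(\eta_k,\Om_k)$. Let $A_n=\mathfrak a_k/\gamma_k$ for the first layer of block $n$. In the
original units, let $t_n$ be the last firing time of the block plus $\rho^n/5$. Put $T_0=2$ and $T_n=t_{n-1}+\rho^{n-1}$.
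For a vector $z=Fm$ with polar angle $\varphi$, let
$$
V=\big(|z|''-\beta\,\bg\cdot z/|z|\big)/|z| .
$$
We prove the following two statements by induction.
\begin{itemize}
\item[(I$_n$)] $|\log A_n|,|\log s_n|\le2d_0$, and block $n$ fires in the model with strengths $\gamma_kA_n(1+O(J^{-1/2}))$.
Also $|(\eta_k,\Om_k)(t_{n-1})|\asymp M^{-1}q^{\,n_k-n}$ for $k>k_*$.
\item[(II$_n$)] On $[t_{n-1},T_n]$, the vector $z_{k_*}$ satisfies $|\varphi'|+|\varphi''|\le C/M$ and $|V|\le C\ep$.
\end{itemize}
For $n=0$, the vector $z_0$ is constant, and the model is $f=4$, $r=-\frac38+\frac t2+\frac{t^2}2$, $s=1$, up to $O(\delta)$. Here $r$
vanishes at $t=\frac12$ with $W=4$, and the wave $k$ arrives with $\Om_-=\frac3{16}c_k(1+O(h))$. So (I$_0$) and (II$_0$) hold, and block $0$
ends regularly with $A_0=1+O(h)$. Lemma \ref{model}(1) holds for it with $O(\kappa)$ in place of $O(\kappa^2)$. The bounds for
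$t_n-t_{n-1}$ follow from Lemma \ref{model}, and they imply $T_{n+1}\le T_n$.

\vskip .1in
{\bf Step 1. The paths follow the model}. Let $z=Fm$ and $\tilde z=F\tilde m$ for one path. Put $\hat z=z/|z|$ and
$\tilde z=\tilde x\hat z+c\hat z^\perp/|z|$, where $c=\det(z,\tilde z)=O(1/M)$ is constant. Then
$z\cdot\tilde z'-\tilde z\cdot z'=|z|\tilde x'-\tilde x|z|'-2c\varphi'$. Differentiating and using (\ref{path}), we get
\begin{equation}\label{polar}
\tilde x''=\tilde\beta\,\bg\cdot\hat z+V\tilde x+\frac{2c\varphi''}{|z|}-\frac{\beta c\,\bg\cdot\hat z^\perp}{|z|^2}.
\end{equation}
The last two terms are $O(\ep)$ when $|z|$ is bounded below and $\varphi''$ is bounded.

Call $F_k$ \emph{flat} on an interval if its $y$-components are bounded in $C^2$ and its $x$-components are $o_M(1)$-close in $C^2$ to
the model with the kicks after layer $k$ omitted. By (II$_n$) and (\ref{polar}), applied to the two columns, $F_{k_*}$ is flat on
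$[t_{n-1},T_n]$. Here and below the errors (\ref{err}) are negligible, because $\delta=M^{-10}$.

Now add the layers of block $n$ one at a time. Before $\tau_k$ the function $r_{\si_k}$ does not vanish, and $F_{k-1}$ is flat near and
after $\tau_k$. By Lemma \ref{pass}, $\eta_k$ is bounded, is $O(1/M)$ on compact sets before $\tau_k$, and follows (\ref{restart}) afterwards.
There is no further pass, since $x_k>0$. Adding $P_k$ therefore produces the kick (\ref{kick}). So $F_k$ is flat away from the firing
times. On the whole of $[t_{n-1},T_n]$, its $x$-components are uniformly close to the model and its $y$-components are bounded.

Next consider the later layers on window $n$. Each makes two passes. If $F_{k-1}$ is flat near them, Lemma \ref{pass} gives
\begin{equation}\label{late}
|\eta_k|+|\Om_k|\le CMq^{\,n_k-n}.
\end{equation}
The finitely many layers of blocks $n+1$ and $n+2$ pass at distinct times, which are separated from the passes of all subsequent
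layers. They contribute $O(1/M)$ uniformly, and also in $C^2$ away from their own passes and those of earlier layers. For $n_k\ge n+3$ we use
$|z_k|\ge c/M$ in (\ref{amp}). It shows that, near the zeros of $r$, layer $k$ contributes $O(M^4q^{\,n_k-n})$ in $C^2$. These
contributions add up to $O(M^{-2})$. By induction on $k$, every $F_{k-1}$ is flat near the passes of layer $k$, and (\ref{late}) holds.
The transfer matrix $\mathcal T_{k,n}$ of a later layer across window $n$, divided by $M^2$, is $o_M(1)$-close to that of the model,
which has rank one.

\vskip .1in
{\bf Step 2. Proof of (II$_{n+1}$)}. On $[t_n,T_{n+1}]$, the vector $z_{k_*}$ and the vectors $z_k$ of block $n$ are bounded in $C^2$ and bounded
away from zero. For two consecutive ones, $\tilde\varphi-\varphi=\arctan(c/(|z|\tilde x))$ is $O(1/M)$ in $C^2$. Also
$|\tilde z|=\tilde x+O(M^{-2})$ in $C^2$, so (\ref{polar}) gives $\tilde V-V=O(\ep)$. For large $M$ these constants do not depend on the
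constant in (II$_n$). Passing to units $n+1$ multiplies $\varphi'$ by $\rho$, and $\varphi''$ and $V$ by $\rho^2$. Hence (II$_{n+1}$) holds
with the same constant, provided this constant was chosen large enough.

\vskip .1in
{\bf Step 3. All later waves are amplified alike}. Assume (I$_j$) for $j<n$. Let $k,k'$ belong to blocks $\ge n$, and let $j\le n-3$.
In units $j$ we have $|\si_k-\si_{k'}|\le C\rho^{4(n-j)}$. By Step 1, $F_{k-1}-F_{k'-1}$ is $O(M^4q^{\,n-j})=O(\rho^{4(n-j)})$ on window $j$,
uniformly and in $C^2$ near the two passes. Lemma \ref{pass}(2) yields
$$
M^{-2}|\mathcal T_{k,j}-\mathcal T_{k',j}|\le C\rho^{4(n-j)}.
$$
The matrices $M^{-2}\mathcal T_{k,j}$ are close to matrices of rank one. The range of each of these is uniformly transversal to the kernel
of the next, because $\mathcal G\ne0$. Hence they map a small cone about one range into a small cone about the next, and contract angles
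by a factor $o_M(1)$. Consider the vectors $(\eta_k,\Om_k)/c_k$ and $(\eta_{k'},\Om_{k'})/c_{k'}$, which differ by $O(\rho^{4n})$ at $t=0$. The angle between them at $t_j$ is
$O(\rho^{4(n-j)})$, and so is the difference of the logarithms of their growth factors on window $j$. Their relative difference at
$t_{n-N}$ is therefore at most $C\rho^{4N}$.

Fix $N=N(J)$ so large that this changes the strength at the next pass by a relative amount at most $1/J$. On the last $N$ windows, or on all of them if
$n\le N$, the waves follow the model up to $o_M(1)$. In units $j$ we have
$|\si_k|,|\si_{k'}|\le CJ^{-1/2}h_j\rho^{4(n-1-j)}$ with an absolute constant. By the Lipschitz bound in Lemma \ref{model}(1), the strengths
of the two waves at their first pass in window $n$, divided by $c_k$ and $c_{k'}$, agree up to a factor $1+O(J^{-1/2})$.
Applied layer by layer, this gives (I$_n$), once $A_n$ and $s_n$ are shown to stay in the required range.

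Let $o(1)$ now denote a quantity that is as small as we wish when first $J$ and then $M$ are large, and put $U_j=\log A_j$. We compare the
first layers of blocks $j$ and $j+1$ and use Lemma \ref{model}(1) and the definition of $G_j$. This gives $U_1=O(\kappa)+o(1)$ and, for $1\le j<n$,
\begin{equation}\label{Urec}
U_{j+1}=-U_j+O(\kappa^2)+o(1)+\begin{cases}\frac\kappa5\,(e^{U_j}/s_j-1),& j\mbox{ odd},\\ 0,& j\mbox{ even}.\end{cases}
\end{equation}

\vskip .1in
{\bf Step 4. The amplitude and the slope are trapped}. For $j\le n$, let $e^{B_j}$ be the slope at the fixed time $t_{n-1}$ of the vector
$z_{k_*}$ that precedes block $j$. By (II$_j$), $e^{B_j}=s_j+O(\ep)$. By Step 2, $B_1$ and all $B_{j+1}-B_j$ are $O(\ep)$. The angle from
$z_{k-1}$ to $z_k$ is $(\si_{k-1}-\si_k+o_M(1))/(Mx_{k-1}x_k)$. For $1\le j\le n-2$, Lemma \ref{model}(2) applies at the time $t_{n-1}$ and gives
$$
e^{B_{j+1}}-e^{B_j}=\ep\big(\tfrac12(-1)^je^{U_j}+O(\kappa)+o(1)\big).
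$$
Together with (\ref{Urec}) this shows that, for odd $j\le n-3$,
\begin{align*}
U_{j+2}&=U_j-\tfrac\kappa5\big(e^{U_j-B_j}-1\big)+O(\kappa^2)+o(1),\\
B_{j+2}&=B_j-\ep e^{-B_j}\big(\sinh U_j+O(\kappa)+o(1)\big).
\end{align*}
Choose $\kappa\ll d_0$, and then $J$ and $M$ so that $o(1)$ and $O(\ep)$ are at most $\kappa^2$. The region
$$
|B|\le d_0,\qquad |U-B|\le d_0/2
$$
contains $(U_1,B_1)$ and is invariant. Indeed, $|U-B|$ is contracted by a factor $1-\kappa/10$ up to $O(\kappa^2)$. If $|B|\ge3d_0/4$, then $U$
has the sign of $B$ and $|U|\ge d_0/4$, so $|B|$ decreases. The at most three remaining indices change $B$ by $O(\ep)$ and $|U|$ by
$O(\kappa)$. Hence $|U_n|,|\log s_n|\le2d_0$, and the induction is complete.

\vskip .1in
Finally, fix $M$. The coefficients of (\ref{amp}) are now bounded. So (\ref{cb}) follows from Step 1 and (\ref{late}) by summing over the layers,
first in $C^1$ and then in $C^2$. By the cone property in Step 3, the norm of a product of consecutive $\mathcal T_{k,j}$ is comparable to the
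growth of $(\eta_k,\Om_k)$ over the same windows. By (I$_j$), this growth is comparable to $q^{-1}$ raised to the number of windows. The first and the last time intervals contribute bounded factors. This completes the proof of
Proposition \ref{cascade}.
\end{proof}

\vskip .3in
\section{Proof of Theorem \ref{main}}

This section shows that solutions of (\ref{gb}) obey the hypothesis of Proposition \ref{cascade}. The proof has five steps. The first
constructs the data and sets up a continuity argument. The second bounds the oscillation of $D$ at each scale. The third adds up the scales and
recovers the layers. The fourth controls the fluid far from the singularity, and the last draws the conclusions.

\vskip .1in
From now on $\kappa,J,M$ are fixed, and constants may depend on them. The letter $K$ denotes powers $\rho^{-C}$ with an absolute exponent, which may change from
line to line. Since $q\asymp M^{-2}$, we may assume that $K\le q^{-1/100}$. We begin with a bound for waves of arbitrary direction. It says that no wave
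grows faster than the layers do.

\begin{lemma}\label{symbol}
Assume (\ref{err}). Let $k$ be the first layer of block $n$, and call $\min\{n,n_t\}$ the stage of $t$. Let $(F,b)$ be a path with
$|b-b_{k-1}|\le C\rho^{4n}$ and $|F-F_{k-1}|_j\le C\rho^{4(n-j)}$ at times of stage $j$. Let $t'\le t$ have stages $j'\le j$. Write (\ref{amp})
along $(F,b)$ in units $j$, with a unit vector $l$ and $m=l^\perp$.
\begin{enumerate}
\item As a function of $l$, the transfer matrix from $t'$ to $t$ has $C^4$ norm at most $C(K/q)^{j-j'}$.
\item Let $\eta(0)=0$. The map from $(\eta'(0)\,m\otimes l,\ \vartheta l)$ in the original units to $\eta(t)\,m\otimes l$ and its first two time
derivatives in units $j$ is given by an even symbol of $C^4$ norm at most $Cq^{-j}$. At $l=(0,1)$ this symbol is at most $CK^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\si\in\R\cup\{\infty\}$ be the direction in the original units. Let $i$ be the largest integer in $[j',j]$ with $|\si|\le\rho^{4i}$, and $i=j'$ if
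there is none. At a stage $j''<i$, in units $j''$, the coefficients of (\ref{amp}) for $m_\si$ differ from those of layer $k$ by $O(\rho^{4(i-j'')})$.
These errors are summable, and each stage has bounded length in its own units. By Proposition \ref{cascade} and variation of constants, the transfer
matrix up to the end of stage $i$ is at most $Cq^{\,j'-i}$.

At a stage $j''>i$, normalize $m$ to have length one in units $j''$. Then $|z|\asymp1$ and $\beta=O(\rho^{4(j''-i)})$. In the norm $|\eta|+C_*|\Om|$
with $C_*$ large, the stage contributes a factor at most $\exp(1+C\rho^{4(j''-i)})$. The change of units contributes a factor $K$. Altogether we get
the bound $Cq^{\,j'-i}K^{j-i}$. For $j'=0$ the response to $\vartheta$ obeys the same bound, since $\vartheta$ decreases under the changes of units up
to stage $i$ and grows by at most $K$ per stage afterwards.

Replace $|z|^2$ by $z\cdot z$. The argument then applies to complex directions within a small fixed distance of the given one, measured in units $i$.
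Cauchy's estimate bounds the angular derivatives in units $i$, and passing to units $j$ costs $K^{j-i}$. Expressing the input at $t'$ in units $j$ costs $K^{j-j'}$.
This proves (1). In (2), the numbers $\eta'(0)$ and $\vartheta$ are read off from the input by smooth even symbols in the original units. The bound is then
$Cq^{-i}K^{j-i}\le Cq^{-j}$, and $i=0$ when $l=(0,1)$.
\end{proof}

\vskip .1in
\begin{proof}[Proof of Theorem \ref{main}]
We choose a small $\mu>0$ and then let $\al$ be small. Constants do not depend on $\al$. They depend on $\mu$ only when written $C_\mu$.

\vskip .1in
{\bf Step 1. Construction of the data}. Let $i_n=\lceil n\al^{-1}\log_2(1/q)\rceil$, so that $2^{-\al i_n}\asymp q^n$. Divide the integers in
$[i_n,i_{n+1})$ into consecutive groups $[i(k),i(k+1))$ of nearly equal sizes $N_k\asymp1/\al$, one for each layer with $n_k=n$. For $k\ge1$, let
$\langle\cdot\rangle_k$ be the average over $\varrho\in[1,2]$ and $|\si-\si_k|\le\mu\rho^{4n_k}$ against a fixed smooth bump function, rescaled to this rectangle,
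with $m=m_\si$ and $l=l_\si$. For $k=0$ use $m=(1,-\si)$, $l=(\si,1)$ and $|\si|\le\mu$. We take the bump function even in its second variable. Define
\begin{equation}\label{data}
\begin{split}
u^\sharp(La)&=L\sum_{k\ge0}\frac{c_k}{N_k}\sum_{i(k)\le i<i(k+1)}\Big\langle m\,\frac{\sin(2^i\varrho\,l\cdot a)}{2^i\varrho}\Big\rangle_k,\\
\theta^\sharp(La)&=\frac1{N_0}\sum_{0\le i<i(1)}\Big\langle\frac{\sin(2^i\varrho\,l\cdot a)}{2^i\varrho}\Big\rangle_0 .
\end{split}
\end{equation}
We call the $i$-th term a packet. Its gradient is $O(\al2^{-\al i})$ times a function of $2^i(a_1,\rho^{4n_k}a_2)$ that lies in a bounded set of
Schwartz functions. Hence $(u^\sharp,\theta^\sharp)\in\cX^\al$, and it is smooth away from $0$. Cut off its stream function and its temperature between
$|a|=1/\al$ and $|a|=2/\al$. This changes it by $O(\al^{100})$ and gives a compactly supported datum $\mathcal U$.

\vskip .05in
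\noindent\emph{Claim. Let $\mathcal V\in\cX_0^\al$ be a datum whose solution $(v,\theta_v)$ of (\ref{gb}) exists on $[0,2]$. Let $|x_N|\to\infty$, and let
$\mathcal E_N\to0$ in $\cX^\al$. For large $N$, the solution with datum $\mathcal U+\mathcal V(\cdot+x_N)+\mathcal E_N$ has a lifespan $T<2$ and satisfies
(\ref{rate}).}

\vskip .05in
Put $|a|_j=|(a_1,\rho^{4j}a_2)|$, and let $B_j(a,d)$ be the corresponding balls. They are round in units $j$. For $a\ne0$ let $n_a$ be the largest $n$
with $|a|_n\le2^{-i_n}$, and $n_a=0$ if there is none. To a pair $(t,a)$ we attach
$$
j=\min\{n_a,n_t\},\qquad R=|a|_j,\qquad w=R^\al q^{-j}.
$$
The weight $w$ measures the current size of the packets at the scale of $a$. Let $R_0=\al^{-10}$, and note that $w\le C$ for $|a|\le4R_0$.
Let $(F^i,b^i)$ be the path of the particle $a^i=(2^{-i},0)$, and set $(F_k,b_k)=(F^{i(k+1)},b^{i(k+1)})$. The second condition in (\ref{err}) follows
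from (\ref{data}), with $C_\mu\al$ in place of $\delta$.

We assume the following four bounds on an interval $[0,t_*]$ and improve them.
\begin{itemize}
\item[(B1)] If $0<|a|\le\frac32R_0$ and $d=|a'-a|_j\le R/10$, then
$$
|D(a')-D(a)|_j\le\al^{3/4}w^{3/4}(d/R)^{1/2}+\al^3d^\al q^{-j}.
$$
\item[(B2)] $\big\|F^i-F_{k-1}-\frac{i-i(k)}{N_k}P_k\big\|_{n_k}\le\delta$ for $k\ge0$ and $i(k)\le i\le i(k+1)$.
\item[(B3)] $D-L$, $\p_tD$ and $\p_t^2D$ have $C^\al$ norm at most $\al^{10}$ on $\{R_0\le|a|\le4R_0\}$.
\item[(B4)] $|\na u(X(t,a),t)|\le1+\sup_{[0,2]}\|\na v\|_{L^\infty}$ for $|a|\ge R_0$.
\end{itemize}
By (B2), Proposition \ref{cascade} applies.

\vskip .1in
{\bf Step 2. The oscillation at one scale}. In Steps 2 and 3 we cut off $X-La$ and $\Theta$, minus their means on the annulus, between $|a|=2R_0$ and
$|a|=3R_0$. We keep the same notation. By (B3), this creates an error $O(\al^{10})$ in (\ref{path}), supported in $|a|\ge2R_0$. For large $N$, the gradients of the
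initial data differ from those of (\ref{data}) by at most $\al^5$ in $C^\al$.

Fix $(t,a)$ with $0<|a|\le\frac74R_0$. For $a'\ne0$ put $d=|a'-a|_j$, $R'=|a'|_j$ and
$$
\Xi(a')=\begin{cases}\al^{3/4}w^{3/4}(d/R)^{1/2}+\al^3d^\al q^{-j},& d\le R/10,\\ \al^{3/4}w^{3/4}(R'/R+R/R')^{1/8},& d>R/10.\end{cases}
$$
The index attached to $(t,a')$ differs from $j$ by at most $2+C\al|\log(R'/R)|$, and a change of index by one costs a constant factor. Chaining (B1) and (B3) through
dyadic annuli therefore gives $|D(a')-D(a)|_j\le C\,\Xi(a')$. Apply this at an earlier time $t'$, with index $j'$, and convert to units $j$. We get
\begin{equation}\label{chain}
|D(a')-D(a)|_j(t')\le C(Kq^{3/4})^{j-j'}\,\Xi(a').
\end{equation}
By (\ref{data}), $\na\Theta(a')-\na\Theta(a)$ obeys the same bound.

The path $(F,b)$ of $a$ satisfies the hypothesis of Lemma \ref{symbol} with $n=n_a$. Indeed, for $|a|\le1$ we compare it with $F^i$, where
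$2^{-i}\asymp|a|_{n_a}$, by the chained bound, and then use (B2) and (\ref{cb}). For $|a|\ge1$, (B1) and (B3) give
\begin{equation}\label{outer}
|D(a)-L|_0\le C\al^{3/4}\log(1/\al).
\end{equation}
In particular, $|D(a)|_j\le C$.

Write $D(a')=F(I+Z(a'))$ and $\na\Theta(a')=b+\na\phi(a')$. The matrix $Z$ is a gradient, and $Z=0$ at $t=0$. By (\ref{path}), $F''-\bg\otimes b=-\Pi F$ with $\Pi$ symmetric, and hence
$$
D''-\bg\otimes\na\Theta=-\Pi D+\mathcal L,\qquad \mathcal L=FZ''+2F'Z'+\bg\otimes(Z^Tb-\na\phi).
$$
Writing $[\,\cdot\,]$ for the antisymmetric part of a matrix, (\ref{path}) at $a'$ becomes
\begin{equation}\label{Zeq}
\tr Z=f_1:=-\det Z,\qquad [F^T\mathcal L]=f_2:=-[Z^TF^T\mathcal L],
\end{equation}
plus the cutoff error, which we include in $f_1$ and $f_2$. In units $j$, (\ref{chain}) gives
\begin{equation}\label{src}
|f_1|+|f_1'|+|f_1''|+|f_2|\le C(Kq^{3/2})^{j-j'}\,\Xi^2\qquad\mbox{at time }t'.
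\end{equation}
The cutoff error obeys this bound as well, because $R\le2^{-i_j}$ when $j\ge1$.

The left sides of (\ref{Zeq}) have coefficients independent of $a'$, and all terms are constant for large $|a'|$. We subtract these constants and take the Fourier
transform in units $j$. At a frequency with direction $l$ we have $\widehat Z=(\eta m+\widehat f_1l)\otimes l$ and $\widehat{\na\phi}=\vartheta l$. The second equation in
(\ref{Zeq}) is then exactly (\ref{amp}), with a source that is linear in $\widehat f_1,\widehat f_1',\widehat f_1''$ and $\widehat f_2$. Modulo constants, Duhamel's formula gives
$$
Z=Z^\sharp+Z^{\rm p}+Z^{\rm n},
$$
where $Z^\sharp$ is the linear evolution of (\ref{data}), $Z^{\rm p}$ is the linear evolution of the perturbation, and $Z^{\rm n}$ collects all terms containing $f_1$ or $f_2$.
The following estimates are in units $j$ and include two time derivatives. Let $d\le CR$.

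By Lemma \ref{symbol}(1), Lemma \ref{CZ} and (\ref{src}), the mean oscillation of $Z^{\rm n}$ on $B_j(a,d)$ is at most
\begin{align*}
&C\sum_{j'\le j}(Kq^{1/2})^{j-j'}\sum_{i\ge0}2^{-i}\Big(\avg_{B_j(a,2^id)}\Xi^4\Big)^{1/2}\\
&\qquad\le C\al^{3/2}w^{3/2}(d/R)^{3/4}+C\al^6(d^\al q^{-j})^2 .
\end{align*}
For $Z^{\rm p}$, split each entry $\psi$ of the initial perturbation as $(\psi-\psi^0)+\psi^0$, where $\psi^0(a')=\psi(a_1,a_2')$. The first part is at most
$\al^5|a_1'-a_1|^\al\le\al^5|a'-a|_j^\al$. On the second part the multiplier acts by its value at $l=(0,1)$. By Lemma \ref{symbol}(2) and Lemma \ref{CZ},
the mean oscillation of $Z^{\rm p}$ is at most
$$
C\al^5q^{-j}d^\al+C\al^5K^j(\rho^{-4j}d)^\al\le C\al^5q^{-j}d^\al .
$$
We sum these bounds over the radii $d,d/2,d/4,\dots$. For any set $B\subset B_j(a,d)$ of comparable measure, we obtain
\begin{equation}\label{rem}
\big|(Z-Z^\sharp)(a)-\avg_B(Z-Z^\sharp)\big|\le C\al^{3/2}w^{3/2}(d/R)^{3/4}+C\al^4d^\al q^{-j}.
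\end{equation}

The term $Z^\sharp$ is explicit. It is the sum over all packets of $H_k(2^ia')$, where
$$
H_k(y)=N_k^{-1}\big\langle\eta\,m\otimes l\,\cos(\varrho\,l\cdot y)\big\rangle_k
$$
and $\eta$ solves (\ref{amp}) along $(F,b)$ with $\vartheta=\vartheta_k$, $\eta(0)=0$ and $\eta'(0)=c_k$. Lemma \ref{symbol}(2) and integration by parts give
\begin{equation}\label{pack}
|H_k|+|\na H_k|\le C_\mu\,\al\,q^{\,n_k-j}K^{(j-n_k)_+}\big(1+|y|_{\max\{j,n_k\}}\big)^{-2},
\end{equation}
where the gradient is measured with respect to $|\cdot|_j$. For the $i$-th packet,
\begin{equation}\label{pack2}
q^{\,n_k-j}K^{(j-n_k)_+}\le Cw\,\mathfrak r_i^{1/4},\qquad q^{\,n_k-j}K^{|j-n_k|}\le Cw^{3/4}\mathfrak r_i^{1/4},
\end{equation}
where $\mathfrak r_i=\max\{2^iR,(2^iR)^{-1}\}$. Summing over $i$, we find $|\na Z^\sharp|\le C_\mu\al w^{3/4}/R$ wherever $|a'|_j\asymp R$.

Now take $a,a'$ as in (B1). Compare both $D(a)$ and $D(a')$ with the average of $D$ on $B_j(a,d)$, using (\ref{rem}) at $a$ and at $a'$. The result is
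$$
|D(a')-D(a)|_j\le C_\mu\,\al\,w^{3/4}(d/R)^{3/4}+C\al^4d^\al q^{-j}.
$$
This improves (B1) by a factor $C_\mu\al^{1/4}$.

\vskip .1in
{\bf Step 3. Summation over the scales of one layer}. Fix $k$, and put $n=n_k$ and $j=\min\{n,n_t\}$. At the points $a^i$ with $i(k)\le i\le i(k+1)$ we have
$w\asymp q^{n-j}$. Let $\bar D^i$ be the average of $D$ on $B_j(0,2^{-i})$. We apply Step 2 with $a=a^i$.

Let $\bar H(i')$ be the average of $H_k$ on $B_j(0,2^{i'})$. By (\ref{pack}), using only the decay in $y_1$,
$$
|\bar H(i')-H_k(0)|\le C_\mu\al w\,2^{i'},\qquad |\bar H(i')|\le C_\mu\al w\,2^{-i'}.
$$
The other layers obey the same bounds with the extra factor in the first part of (\ref{pack2}). Together with (\ref{rem}), this gives $|F^i-\bar D^i|_j\le C_\mu\al w$.

In $\bar D^{i+1}-\bar D^i$, the packets of layer $k$ contribute $F^i$ times the telescoping sum
$$
\sum_{i(k)\le i'<i(k+1)}\big(\bar H(i'-i-1)-\bar H(i'-i)\big)=H_k(0)+O\big(C_\mu\al w\,2^{-d_i}\big).
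$$
Here $d_i$ is the distance from $i$ to the ends of its group. The other packets contribute $O(C_\mu\al w\,2^{-d_i/2})$, and (\ref{rem}) contributes
$O(\al^{3/2}w)$. There are $O(1/\al)$ indices in the group, so
\begin{equation}\label{sum}
\Big\|F^i-F_{k-1}-\frac1{N_k}\sum_{i(k)\le i'<i}\mathcal P^{i'}\Big\|_n\le C_\mu\al^{1/2},\qquad
\mathcal P^{i}=\big\langle\eta\,F^{i}m\otimes l\big\rangle_k,
\end{equation}
where $\eta$ is computed along $(F^i,b^i)$. For $k=0$ we have also used (\ref{outer}).

Let $e_i$ be the left side of (B2). Equation (\ref{amp}) depends on the path only through $Fm$ and $b\cdot m$, and $P_km_k=0$. At stage $j$, the vector $F^im$ therefore
differs from $z_k$ by at most $C(e_iq^{n-j}+\mu\rho^{4(n-j)})$ in $C^2$. Likewise, $b^i\cdot m$ differs from $b_{k-1}\cdot m_k$ by at most
$(C\mu+C_\mu\al)\rho^{4n}$. These errors are summable over $j\le n$. Variation of constants, as in Lemma \ref{symbol}, gives
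$$
\|\mathcal P^i-P_k\|_n\le C(e_i+\mu)+C_\mu\al .
$$
Inserting this in (\ref{sum}) and applying the discrete Gronwall inequality, we conclude that $e_i\le C\mu+C_\mu\al^{1/2}$. By taking $\mu$ and then $\al$ small, we
improve (B2) by any desired factor.

\vskip .1in
{\bf Step 4. The exterior region}. We return to the solution without cutoff, fix $\al$, and let $N\to\infty$. Since $|D(a)|_j\le C$,
\begin{equation}\label{inner}
|\na u\circ X|\le C\rho^{-j},\qquad |\na\theta\circ X|\le C\rho^{-2j}\qquad\mbox{for }|a|\le R_0 .
\end{equation}
Call the image of $\{|a|\le3/\al\}$ the core. The set $\{n_a\ge n\}$ has area at most $C\rho^{-4n}4^{-i_n}$ for $n\ge1$. So the vorticity $\om$ and $\na\theta$ have $L^2$ norm at
most $C/\al$ on the core. The $L^2(\R^2)$ norms of $u$ and $\theta$ are bounded uniformly in $N$.

On $\{|a|\ge1\}$, the matrices $D$ and $D^{-1}$ are bounded by (B4) and (\ref{outer}). Moreover,
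\begin{equation}\label{cauchy}
\na\theta\circ X=D^{-T}\na\Theta,\qquad \p_t(\om\circ X)=\ep M\,\Gamma\,\p_1\theta\circ X,\qquad \p_tD=(\na u\circ X)D .
\end{equation}
The interior Schauder estimate bounds $u$ in $C^{1,\al}$ on a ball by $\|u\|_{L^2}$ and the $C^\al$ norm of $\om$ on the doubled ball. We use it for $|a|\ge R_0$, and we use
(B1) for $1\le|a|\le R_0$. Then (\ref{cauchy}) yields a linear Gronwall inequality for the $C^\al$ norm of $D$ on $\{|a|\ge1\}$. Hence this norm, and the
$C^{1,\al}$ norm of $(u,\theta)$ outside the core, are bounded uniformly in $N$. The data tend to zero in $C^{1,\al}$ on every set $\{2/\al\le|a|\le R\}$, because
$\mathcal V\in\cX_0^\al$. By (\ref{cauchy}), $\om$ and $\na\theta$ tend to zero in $C^\al$ on the image of such a set.

The functions $\na u$ and $\na^2p$ are singular integrals of $\om$ and of $\Delta p=\bg\cdot\na\theta-\tr(\na u)^2$. Cut the kernels smoothly at a distance $R$. After
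integration by parts, the far parts are $O(R^{-2})$ in $C^1$, uniformly in $N$, by the $L^2$ bounds. We let $N\to\infty$ and then $R\to\infty$. On bounded sets, $\na u$ is then
equal, up to $o(1)$ in $C^\al$, to the field generated by the vorticity smoothly localized to the core. This field has $L^2$ norm at most $C/\al$, and it is $O(\al^{-2}d^{-2})$ at a distance $d$ from the
core. The particles with $|a|\ge R_0$ are at a distance at least $cR_0$ from the core. At those of them that lie in a bounded set, both $\na u$ and $\na^2p$ are therefore
$O(\al^{-2}R_0^{-2})+o(1)=O(\al^{18})$ in $C^\al$. By (\ref{cauchy}) and $\p_t^2D=-(\na^2p\circ X)D+\bg\otimes\na\Theta$, this improves (B3).

Suppose that $|\na u\circ X|\ge\frac12+\sup\|\na v\|_{L^\infty}$ at some times $t^{(N)}\le t_*$ and labels $|a_N|\ge R_0$, for infinitely many $N$. By the previous paragraph,
$|a_N|\to\infty$. Translate $La_N$ to the origin. The velocity outside the core is bounded, so the core recedes to infinity. The equations give equicontinuity in time with values in
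distributions. By the uniform $C^{1,\al}$ bounds, a subsequence converges in $C^1_{\rm loc}$, uniformly in time, to a Lipschitz solution of (\ref{gb}) in $L^2$. Its datum is zero or a translate of
$\mathcal V$. By uniqueness, its velocity is zero or a translate of $v$, which is a contradiction. So (B4) improves as well.

\vskip .1in
{\bf Step 5. Conclusion}. The bounds (B1)--(B4) hold at $t=0$ for large $N$. Indeed, $D=L$, $Z=0$ and $\p_tD$ is explicit at that time. The sources in (\ref{src}) then involve only
$\p_tD$, so Steps 4, 2 and 3 apply without any assumption. Within a window, the best constants in (B1)--(B4) vary continuously, because $D$ is $C^2$ in time with
values in $C^\al_{\rm loc}$ and $\na u$ is continuous with values in $L^\infty$. At a time $t_n$ they jump by at most a factor independent of $\mu$, $\al$ and $n$, which is absorbed by the improvements in Steps 2 and 3.

Consequently the four bounds hold up to the smaller of the lifespan $T$ and $t_\infty=\lim t_n<2$. By (\ref{inner}) and (B4), $\na u$ is bounded on each window. So
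the solution cannot break down before $t_\infty$. On window $n$, a particle $a$ with $n_a\ge\max\{n,1\}$ has
$$
|\na\theta\circ X|=|(DS_n)^{-T}S_n\na\Theta|\asymp\rho^{-2n},
$$
since $\na\Theta$ is close to $(0,1)$. Hence $T=t_\infty$. As $T-t\asymp\rho^n$ on window $n$, we obtain (\ref{rate}) from this and (\ref{inner}). The Claim is proved.

Since the sequence $\mathcal E_N$ was arbitrary, there is $x_0$ such that a whole ball in $\cX^\al$ about $\mathcal U(\cdot-x_0)+\mathcal V$ consists of data that blow up and satisfy
(\ref{rate}).

To prove (1), write $u=e^{-\nu t}\tilde u(x,\tilde t)$ and $\theta=\ep Me^{-\lambda t}\tilde\theta(x,\tilde t)$, where $d\tilde t=e^{-\nu t}dt$. Then $(\tilde u,\tilde\theta)$
solves (\ref{gb}) with $\Gamma=e^{(2\nu-\lambda)t}$. The further substitution $\tilde u=\tau u_1(x,\tau\tilde t)$, $\tilde\theta=\tau^2\theta_1(x,\tau\tilde t)$ with large $\tau$ makes
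$\|\Gamma-1\|_{C^1[0,2]}\le\delta$. It remains to take $\mathcal V=0$.

To prove (2), let $(u_0,\theta_0)\in\cX_0^\al$ have a global solution. Now $\Gamma=1$, and the same substitution is available for every $\tau$. We take $\tau$ small and
$\mathcal V=(u_0/\tau,\ \theta_0/(\ep M\tau^2))$. In the original variables, $\mathcal U$ has norm $O(\tau)$. So there are balls of blow-up data arbitrarily close to $(u_0,\theta_0)$.
Let $\mathcal O$ be the interior of the set of blow-up data in $\cX_0^\al$. We have shown that every global datum lies on the boundary of $\mathcal O$, and the boundary of
an open set is closed and nowhere dense. This completes the proof of Theorem \ref{main}.
\end{proof}

\vskip .3in
\appendix
\section{Functional spaces}

This appendix collects the standard facts used above. For $0<\al<1$,
$$
\|f\|_{C^\al}=\|f\|_{L^\infty}+\sup_{x\ne y}\frac{|f(x)-f(y)|}{|x-y|^\al},\qquad \|f\|_{C^{1,\al}}=\|f\|_{L^\infty}+\|\na f\|_{C^\al},
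$$
and $\cX^\al$ carries the sum of the $C^{1,\al}$ and $L^2$ norms. The local theory is classical (see, e.g., \cite{CKN,Dan}). It is not affected by damping or by the factor $\Gamma$.

\begin{prop}
Every datum in $\cX^\al$ has a unique maximal solution $(u,\theta)\in L^\infty_{\rm loc}([0,T);\cX^\al)\cap C([0,T);L^2)$, and
$\na p\in L^\infty_{\rm loc}([0,T);C^{1,\al})$. If $T<\infty$, then $\int_0^T\|\na u\|_{L^\infty}dt=\infty$.
\end{prop}

Uniqueness holds among all Lipschitz solutions in $L^2$, by the energy estimate for the difference (see \cite[Section 2, Step 5]{ACWX}). Since $\p_t^2D$ is bounded in $C^\al$,
both $D$ and $\p_tD$ are continuous with values in $C^\al$. Differentiating $\det D=1/M$ twice and using (\ref{path}) gives an elliptic div-curl system for $X_{tt}$,
whose coefficients and sources involve only $D$, $\p_tD$, $\bg$ and $\na\Theta$. By the Schauder estimate, $\p_t^2D$ is continuous with values in $C^\al_{\rm loc}$.

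\vskip .1in
The mean oscillation of $f$ on a ball $B$ is $\osc(f;B)=\inf_c(\avg_B|f-c|^2)^{1/2}$.

\begin{lemma}\label{CZ}
Let $\mathcal M$ be a Fourier multiplier on $\R^2$ whose symbol $\mathfrak m$ is even and homogeneous of degree zero. Let $f$ be bounded, so that $\mathcal Mf$ is defined modulo
constants. For every ball $B$ and every constant $c$,
$$
\osc(\mathcal Mf;B)\le C\,\|\mathfrak m\|_{C^4(S^1)}\sum_{i\ge0}2^{-i}\Big(\avg_{2^iB}|f-c|^2\Big)^{1/2}.
$$
If $f$ depends only on $x_2$, then $\mathcal Mf=\mathfrak m(0,1)f$ modulo constants.
\end{lemma}

\begin{proof}
Split $f-c$ into its parts inside and outside $2B$. For the first part use Plancherel's theorem. For the second use the bound $C\|\mathfrak m\|_{C^4}|x|^{-3}$ on the gradient of the kernel,
and sum over dyadic annuli. If $f$ depends only on $x_2$, its Fourier transform is $\delta_0(\xi_1)$ times a distribution in $\xi_2$, and $\mathfrak m=\mathfrak m(0,1)$ on the
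line $\xi_1=0$ away from the origin.
\end{proof}

\vskip .3in
\begin{thebibliography}{99}

\bibitem{ACWX} D. Adhikari, C. Cao, J. Wu and X. Xu, Small global solutions to the damped two-dimensional Boussinesq equations, arXiv:1308.1723.

\bibitem{AB} L. Alp\"oge and T. Buckmaster, Blowup for the Boussinesq equations with smooth forcing, manuscript, 2026.

\bibitem{BBCD} J. Bedrossian, R. Bianchini, M. Coti Zelati and M. Dolce, Nonlinear inviscid damping and shear-buoyancy instability in the two-dimensional Boussinesq equations, {\it Comm. Pure Appl. Math.} {\bf 76} (2023).

\bibitem{CKN} D. Chae, S.-K. Kim and H.-S. Nam, Local existence and blow-up criterion of H\"older continuous solutions of the Boussinesq equations, {\it Nagoya Math. J.} {\bf 155} (1999), 55--80.

\bibitem{CH1} J. Chen and T. Y. Hou, Finite time blowup of 2D Boussinesq and 3D Euler equations with $C^{1,\alpha}$ velocity and boundary, arXiv:1910.00173.

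\bibitem{CH2} J. Chen and T. Y. Hou, Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data, I and II, arXiv:2210.07191 and arXiv:2305.05660.

\bibitem{CHX} Chen, Hou and Xiang, On finite-time blow-up of the 2D inviscid Boussinesq equations, preprint, 2026 (as described in \cite{SWZ}).

\bibitem{CLM} D. C\'ordoba, A. La\'{\i}n-Sanclemente and L. Mart\'{\i}nez-Zoroa, Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}\cap L^2$ force, 2025.

\bibitem{CMZ} D. C\'ordoba, L. Mart\'{\i}nez-Zoroa and F. Zheng, Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$, 2023.

\bibitem{CLS} E. D. Courant, M. S. Livingston and H. S. Snyder, The strong-focusing synchrotron: a new high energy accelerator, {\it Phys. Rev.} {\bf 88} (1952), 1190--1196.

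\bibitem{CC} A. D. D. Craik and W. O. Criminale, Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations, {\it Proc. Roy. Soc. London A} {\bf 406} (1986), 13--26.

\bibitem{Dan} R. Danchin, Remarks on the lifespan of the solutions to some models of incompressible fluid mechanics, {\it Proc. Amer. Math. Soc.} {\bf 141} (2013), 1979--1993.

\bibitem{E} T. M. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, {\it Ann. of Math.} {\bf 194} (2021), 647--727.

\bibitem{EGM} T. M. Elgindi, T.-E. Ghoul and N. Masmoudi, On the stability of self-similar blow-up for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, arXiv:1910.14071.

\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, Finite-time singularity formation for strong solutions to the Boussinesq system, {\it Ann. PDE} {\bf 6} (2020).

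\bibitem{EP} T. M. Elgindi and F. Pasqualotto, From instability to singularity formation in incompressible fluids, arXiv:2310.19780.

\bibitem{MB} A. J. Majda and A. L. Bertozzi, {\it Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

\bibitem{OAI} OpenAI, Finite time blowup for the Euler equation, manuscript, 2026.

\bibitem{Orr} W. M'F. Orr, The stability or instability of the steady motions of a perfect liquid and of a viscous liquid, {\it Proc. Roy. Irish Acad. A} {\bf 27} (1907).

\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, Finite-time blow-up for axisymmetric Euler equations with swirl, arXiv:2612.10322.

\bibitem{Sh} S. Shkoller, Incompressible Euler blowup below the $C^{1,\frac13}$ threshold, arXiv:2603.10945.

\end{thebibliography}

\end{document}
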